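\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\title{Simple symmetric Venn diagrams for every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a simple, rotationally symmetric Venn diagram with $n$ curves for every prime $n$. Since symmetry forces
$n$ to be prime, this settles the existence problem for such diagrams. They were known up to 13 curves (Mamakani and
Ruskey, 2014) and for 17, 19 and 23 curves (Dzoba, 2026), from 11 curves on by computer search. Our construction is an
explicit recursion on crossing sequences, directed by a tree of binary words that accounts for each necklace of length
$n$ exactly once, and its proof uses no computation. The curves can be taken smooth and strictly convex, which is new
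already for 17 curves. Local changes to the tree give $2^{\Omega(2^n/n^6)}$ pairwise non-isomorphic diagrams.
\end{abstract}

\section{Statement}
A family of $n$ Jordan curves in the plane, meeting in finitely many points, is an \emph{$n$-Venn diagram} if each of
the $2^n$ ways of lying inside some of the curves and outside the others defines a nonempty connected region. The
diagram is \emph{simple} if at most two curves pass through any point, and \emph{symmetric} if its curves are the
images of one curve under the rotations through multiples of $2\pi/n$ about some centre. For $n\ge2$, symmetry forces
$n$ to be prime; this is Henderson's theorem \cite{Hen63}, whose proof was completed by Wagon and Webb \cite{WW08}. Two
or three circles give simple symmetric diagrams. Gr\"unbaum, who raised the question of general primes, found one with
five curves \cite{Gru75}, and he and Edwards found examples with seven \cite{Gru92,Edw98}. If simplicity is dropped,
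the existence problem was solved for $n=11$ by Hamburger \cite{Ham02} and for all primes by Griggs, Killian and Savage
\cite{GKS04}. Killian, Ruskey, Savage and Weston \cite{KRSW04} modified the latter diagrams to have asymptotically at
least half of the $2^n-2$ crossings of a simple diagram. The simple case, the subject of the article of Ruskey, Savage
and Wagon \cite{RSW06}, has since advanced by computer search: Mamakani and Ruskey reached 11 and 13 curves
\cite{MR12,MR14}, and Dzoba reached 17, 19 and 23 with non-monotone diagrams, which cannot be drawn with convex curves
\cite{Dzo26}. To our knowledge no simple symmetric diagram with more than 23 curves has been found before.

\begin{theorem}\label{thm:main}
For every prime $n$ there is a simple symmetric $n$-Venn diagram whose curves are smooth and strictly convex.
Consequently, a simple symmetric Venn diagram with $n\ge2$ curves exists if and only if $n$ is prime.
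\end{theorem}

The proof is by construction. Section~\ref{sec:encoding} reduces the theorem to finding a sequence of adjacent
transpositions that creates each necklace once. Section~\ref{sec:method} builds such a sequence from a suitable tree of
binary words, and Section~\ref{sec:prime} supplies the tree. Section~\ref{sec:properties} shows that the number of
diagrams is doubly exponential in $n$.

Several ingredients come from earlier work. Crossing sequences are the standard encoding of simple monotone diagrams
\cite{BGR99,MMR12,MR12}. Our recursive step is a local form of the doubling in Venn's own construction \cite{Ven80},
and amounts to a row of the lens insertions used in \cite{Dzo26}. Its shape (a sequence, one curve crossing many
others, a reversed sequence) resembles the crosscut symmetry of Mamakani and Ruskey \cite{MR12}, although our two
halves need not mirror each other. Choosing necklace representatives by a code of block lengths is the idea of Griggs,
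Killian and Savage \cite{GKS04}. We use a different code, which is blind to one letter in each block; the resulting
pairing of necklaces was suggested by the pairing of periodic itineraries of unimodal maps \cite{MSS73}.

\section{Encoding}\label{sec:encoding}
Two overlapping unit circles settle $n=2$, so from now on $n$ is an odd prime. The curves are labelled $1,\dots,n$,
read modulo $n$, and a set of curves is identified with its characteristic word $x_1\cdots x_n\in\{0,1\}^n$. A
\emph{necklace} is a class of nonconstant words under cyclic shift. As $n$ is prime, each necklace consists of $n$
distinct words, and there are $m=(2^n-2)/n$ necklaces.

An \emph{order} is a list $\pi=(\pi_1,\dots,\pi_n)$ of all the labels, and its \emph{initial segments} are the sets
$\{\pi_1,\dots,\pi_d\}$. The \emph{swap at level $d$}, for $1\le d<n$, exchanges $\pi_d$ and $\pi_{d+1}$. It changes
only the initial segment of size $d$; we say that it \emph{destroys} the old segment and \emph{creates} the new one. A
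sequence of swaps is written as its list of levels. We write $\pi+2$ for the order obtained by adding 2 to every label.

\begin{proposition}\label{prop:draw}
Suppose that a sequence of $m$ swaps takes an order $\pi$ to $\pi+2$ and creates one word from each necklace. Then
there is a simple symmetric $n$-Venn diagram with smooth, strictly convex curves.
\end{proposition}

\begin{proof}
Let $\pi^0,\dots,\pi^m$ be the successive orders, and define $\pi^k$ for all $k\in\mathbb Z$ by $\pi^{k+m}=\pi^k+2$.
This sequence has period $nm$. Since 2 generates $\mathbb Z_n$, every nonconstant word is created exactly once in a
period.

Let $h_i(k)$ be the position of $i$ in $\pi^k$. Fix a smooth nondecreasing function $\varphi:[0,1]\to[0,1]$ that
equals 0 near 0 and 1 near 1, with $\varphi(\frac12)=\frac12$ and $\varphi'(\frac12)>0$, and put
\[
f_i(k+u)=(1-\varphi(u))\,h_i(k)+\varphi(u)\,h_i(k+1)\qquad(k\in\mathbb Z,\ 0\le u\le1).
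\]
Each $f_i$ is smooth with period $nm$, and $f_{i+2}(\tau+m)=f_i(\tau)$. Over $[k,k+1]$ the graphs of the two swapped
labels cross once, transversally, and no other graphs meet. For a constant $R>n$, let $C_i$ be the Jordan curve given
in polar coordinates by
\[
\rho=R-f_i(\tau),\qquad \tau=nm\theta/2\pi .
\]
Rotation through $2\pi/n$ takes $C_i$ to $C_{i+2}$, so the family is symmetric, and no point is on three curves. The
curvature of $C_i$ has the sign of $\rho^2+2\rho'^2-\rho\rho''$. The derivatives $\rho'$ and $\rho''$ do not depend on
$R$, so for large $R$ the curvature is positive everywhere and $C_i$ is strictly convex.

A point is inside $C_i$ exactly when $f_i(\tau)<R-\rho$. The region inside all the curves and the region outside all
of them are therefore nonempty and connected. For $1\le d<n$, a point off the curves is inside exactly $d$ of them when
$R-\rho$ lies strictly between the $d$-th and the $(d+1)$-st smallest of the values $f_i(\tau)$. These two continuous
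functions of $\tau$ coincide precisely at the swaps of level $d$. Hence each swap of level $d$ opens one connected
region, which closes at the next swap of that level, and the curves containing the region form the set created by the
swap. Each nonconstant word is thus the label of exactly one region.
\end{proof}

\section{Method}\label{sec:method}
For $\ell\ge0$ let $T_\ell=\{1^a0^b:a,b\ge0,\ a+b=\ell\}$, a set of $\ell+1$ words, and let $T_{-1}=\emptyset$. A
\emph{stem} is a binary word $w$ that begins with $01$ and has length $|w|\le n-3$. To a stem we attach the set
\[
N_w=\{\,w\,s\,01\,t:\ s\in\{0,1\},\ t\in T_{n-|w|-3}\,\}
\]
of words of length $n$. The \emph{parent} of a stem of length at least 3 is obtained by deleting its last letter. A
\emph{tree} is a set $W$ of stems, possibly empty, that is closed under taking parents. In this section we turn any
tree into a sequence of swaps that creates a fixed set of $2n-4$ words together with the sets $N_w$, $w\in W$.

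\paragraph{Slides.} Let $w$ be a binary word of length at most $n-1$ with $h$ ones, and put $c=|w|+1$. An order
\emph{fits} $w$ if its first $h$ entries are the positions of the ones of $w$, in any arrangement, and its next
entries are $c,c+1,\dots,n$. The \emph{slide} of $w$ is the sequence
\[
\delta_w=(h+1,\ h+2,\ \dots,\ h+n-c).
\]
Applied to an order that fits $w$, it carries $c$ past $c+1,\dots,n$ and creates the words $w\,01\,t$ with
$t\in T_{n-c-1}$.

\paragraph{The recursion.} Fix a tree $W$. For words $w$ that begin with $01$ and have length at most $n-1$, define
\begin{equation}\label{eq:rec}
\sigma_w=\begin{cases}
\delta_w&\text{if }w\notin W,\\
\sigma_{w1},\ \delta_w,\ \overleftarrow{\sigma_{w0}}&\text{if }w\in W,
\end{cases}
\end{equation}
where commas denote concatenation and the arrow denotes reversal.

\begin{lemma}\label{lem:rec}
Applied to an order that fits $w$, the sequence $\sigma_w$ ends in the same order as $\delta_w$. Counted with
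multiplicity, it creates the words that $\delta_w$ creates, together with the words of $N_v$ for every $v\in W$ that
has $w$ as a prefix.
\end{lemma}

\begin{proof}
We use downward induction on $|w|$. If $w\notin W$, no member of $W$ has $w$ as a prefix, and there is nothing to
prove. Let $w\in W$, and put $Z=(c+2,\dots,n)$. The three parts of $\sigma_w$ move only the entries $c,\dots,n$, and
they do so as follows:
\begin{equation}\label{eq:stages}
(c,\,c+1,\,Z)\ \longrightarrow\ (c,\,Z,\,c+1)\ \longrightarrow\ (Z,\,c+1,\,c)\ \longrightarrow\ (c+1,\,Z,\,c).
\end{equation}
Indeed, the first of these orders fits $w1$, so induction gives the first arrow. The last order fits $w0$, and by
induction $\sigma_{w0}$ takes it to the third, which gives the last arrow. The overall effect is that of $\delta_w$.

Suppose first that $\sigma_{w1}=\delta_{w1}$ and $\sigma_{w0}=\delta_{w0}$, and let $\ell=n-|w|-3$. The first part
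creates the words $w\,1\,01\,t$ with $t\in T_\ell$. The second creates the words $w\,0\,01\,t$ with $t\in T_\ell$, and
then $w\,01\,1^{\ell+1}$. The third creates the words $w\,01\,t$ with $t\in T_{\ell+1}\setminus\{1^{\ell+1}\}$.
Altogether these are the words of $N_w$ and the words created by $\delta_w$.

In general, replacing $\delta_{w1}$ by $\sigma_{w1}$ adds, by induction, the sets $N_v$ with $v\in W$ beginning with
$w1$. For the third part, note that for any sequence of swaps the multiset of created words minus the multiset of
destroyed words depends only on the first and last orders. So $\sigma_{w0}$ exceeds $\delta_{w0}$ by the same multiset
in what it destroys as in what it creates. A sequence run backwards creates what it destroys when run forwards. Hence
replacing $\overleftarrow{\delta_{w0}}$ by $\overleftarrow{\sigma_{w0}}$ adds the sets $N_v$ with $v\in W$ beginning
with $w0$.
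\end{proof}

\paragraph{The sector.} The order $\pi=(2,3,\dots,n,1)$ fits the word $01$. We apply to it the sequence
\[
\sigma(W)=\sigma_{01},\ (n-1),\ (1,2,\dots,n-2).
\]
With $Y=(4,\dots,n)$, its three parts act by
\[
(2,3,Y,1)\ \longrightarrow\ (2,Y,3,1)\ \longrightarrow\ (2,Y,1,3)\ \longrightarrow\ (Y,1,2,3)=\pi+2 .
\]
The slide $\delta_{01}$ creates the words $0101\,t$ with $t\in T_{n-4}$. The last two parts create one cyclic interval
of each size $1,\dots,n-1$; these are cyclic shifts of the words $01\,t$ with $t\in T_{n-2}$. By Lemma~\ref{lem:rec},
the words created by $\sigma(W)$ are therefore, up to cyclic shifts and with multiplicity, the words of
\[
B=\{01\,t:t\in T_{n-2}\}\cup\{0101\,t:t\in T_{n-4}\}
\]
and of the sets $N_w$ with $w\in W$. Call $W$ \emph{complete} if these sets together contain exactly one word from each
necklace. Proposition~\ref{prop:draw} now gives the following.

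\begin{proposition}\label{prop:tree}
If $W$ is a complete tree, then $\sigma(W)$ defines a simple symmetric $n$-Venn diagram with smooth, strictly convex
curves.\qed
\end{proposition}

\section{Every prime}\label{sec:prime}
We now construct a complete tree for every odd prime other than 7, and then treat 7 directly.

\paragraph{Markers.} An \emph{ascent} of a word $x$ of length $n$ is a position $p$ with $x_px_{p+1}=01$, indices being
read modulo $n$. Every nonconstant word has an ascent. Since $n$ is odd and not every position is an ascent, the
ascents split into maximal \emph{runs} $q,q+2,q+4,\dots$, each of which has a last member. The \emph{markers} of $x$
are the last, third last, fifth last, \dots\ members of each run. Equivalently, they form the unique set of positions
satisfying
\begin{equation}\label{eq:marker}
p\text{ is a marker}\iff p\text{ is an ascent and }p+2\text{ is not a marker}.
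\end{equation}
Markers move with the word under cyclic shifts, and any two are at cyclic distance at least~3.

Call $x$ \emph{anchored} if it begins with $01$. The last ascent $p\in\{1,\dots,n\}$ of an anchored word is neither 2
nor $n$, and the letters after position $p+1$ form a word $1^a0^b$. If $p\in\{1,3\}$ then $x\in B$. If $p\ge4$ then
$x\in N_w$, where $w=x_1\cdots x_{p-2}$. Thus $B$ and the sets $N_w$, over all stems $w$, partition the anchored words.
A word of $B$ has exactly one marker, namely its last ascent. We call a stem $w$ \emph{marked} if the last ascent
$p=|w|+2$ is a marker of some word of $N_w$. This is automatic when $|w|\le n-4$, since $p+2$ is then not an ascent.

\begin{lemma}\label{lem:same}
If $w$ is marked, then all words of $N_w$ have the same markers, and they have at least two.
\end{lemma}

\begin{proof}
The ascents of $w\,s\,01\,t$ do not depend on $t$, and the letter $s$ affects only whether $p-2$ is an ascent. Take a
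word of $N_w$ for which $p$ is a marker. By \eqref{eq:marker}, $p-2$ is then excluded whether or not it is an ascent,
so the set of markers of this word satisfies \eqref{eq:marker} for every word of $N_w$. For $s=0$, neither $|w|$ nor
$|w|+1$ is an ascent. So the last occurrence of $01$ in $w$ ends a run and is a second marker.
\end{proof}

\paragraph{Codes.} A \emph{code} is a sequence of $k\ge2$ integers, each at least 3, with sum $n$. Because $n$ is
prime, the $k$ rotations of a code are distinct, and its largest entry is at least 4. If a word has $k\ge2$ markers and
$p$ is one of them, its \emph{code at $p$} lists the gaps between consecutive markers in cyclic order, ending with the
gap from $p$ to the next marker. The \emph{code of a marked stem} $w$ is the code at $|w|+2$ of the words of $N_w$. If
their markers are $q_1<\dots<q_k=|w|+2$, it is
\[
(q_2-q_1,\ \dots,\ q_k-q_{k-1},\ n+q_1-q_k).
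\]
Inside a code, $\alpha$ and $\gamma$ stand for possibly empty lists of entries, and $4^j$ stands for $j\ge0$ entries
equal to 4.

\begin{lemma}\label{lem:parent}
The parent of a marked stem is marked, and its code is obtained from the code of the stem by one of the following
\emph{steps}:
\begin{align*}
\textup{(a)}\quad&(\gamma,d,L)\to(\gamma,d-1,L+1),\quad\text{where }d\ge4;\\
\textup{(b)}\quad&(\gamma,D,4^j,3,L)\to(\gamma,D+2,4^j,L+1);\\
\textup{(c)}\quad&(\gamma,D,4^j,3,L)\to(\gamma,D-2,4^{j+1},L+1);\\
\textup{(d)}\quad&(4^j,3,L)\to(4^j,L+3),\quad\text{where }j\ge1;\\
\textup{(e)}\quad&(4^j,3,L)\to(4^{j+1},L-1).
\end{align*}
\end{lemma}

\begin{proof}
Let $w$ be marked, of length $\ell\ge3$. Its parent $v$ has length at most $n-4$, so it is marked. We compute with
$s=0$. The markers for $w$ are then $\ell+2$ and the last, third last, \dots\ members of each run of occurrences of
$01$ in the linear word $w$. The markers for $v$ are described in the same way, with $\ell+1$ in place of $\ell+2$.

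If $w$ does not end in $01$, then $v$ and $w$ have the same occurrences of $01$, all at positions at most $\ell-2$.
Only the last marker moves, from $\ell+2$ to $\ell+1$. This is step (a).

If $w$ ends in $01$, let $q,q+2,\dots,\ell-1$ be its last run, with $r$ members. In $v$ the last member of this run is
lost and the earlier runs are unchanged. The markers from position $q$ onwards are as follows:
\[
\begin{array}{lll}
&\text{for }w&\text{for }v\\[2pt]
r=2j+1:\quad&q,\ q+4,\ \dots,\ \ell-1,\ \ell+2\qquad&q+2,\ q+6,\ \dots,\ \ell+1\\
r=2j+2:&q+2,\ q+6,\ \dots,\ \ell-1,\ \ell+2\qquad&q,\ q+4,\ \dots,\ \ell+1.
\end{array}
\]
For $w$ the gaps between them are $4^j,3$. For $v$ they are $4^j$ when $r$ is odd and $4^{j+1}$ when $r$ is even, and
the first of these markers has moved by $+2$ or $-2$ respectively. If $q>1$, there is an earlier run and hence an
earlier marker, and we obtain (b) or (c). If $q=1$, the gap that changes by $\pm2$ is the last one, and we obtain (d)
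or (e). In (d) we have $j\ge1$, since $\ell=2r\ge3$.
\end{proof}

\paragraph{The selection rule.} We shall select one code from each rotation class so that steps lead from selected
codes to selected codes. Putting a largest entry last almost works. It can fail at step (b), where another entry gains
2 while the last entry gains only 1, and the following exceptions repair this. A code is \emph{linked} if it has one of
the forms
\[
\text{(I)}\ \ (\alpha,L,4^j,L),\qquad
\text{(II)}\ \ (\alpha,3,L+1,4^j,L),\qquad
\text{(III)}\ \ (\alpha,3,L,4^j,3,L),
\]
where $L\ge5$ and every entry of $\alpha$ is less than $L$.

A rotation class contains at most one linked code. Indeed, a linked code has two entries that exceed all the others,
and it ends in one of them. If the two are unequal, it has form (II) and ends in the smaller. Suppose that they are
equal and that both rotations ending in them are linked. In (III) both are preceded by 3, while in (I) the last is not,
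so the two rotations have the same form. The class is then that of $(4^i,L,4^j,L)$ or of $(4^i,3,L,4^j,3,L)$, and both
have even sum, whereas $n$ is odd.

In each rotation class we \emph{select} one code:
\begin{enumerate}
\item If the class contains a linked code, select it.
\item Otherwise select a rotation that ends in a largest entry, taking one whose second last entry is not 3 if there is
one. Any remaining tie is broken arbitrarily, say lexicographically.
\end{enumerate}
Of the three linked forms, only (II) has a unique largest entry. So the rule has this consequence:
\begin{itemize}
\item[$(*)$] A code whose last entry exceeds all the others is selected, unless it has the form $(4^j,L,\alpha,3,L+1)$
with $L\ge5$ and all entries of $\alpha$ less than $L$.
\end{itemize}

\begin{lemma}\label{lem:closed}
Let $n\ne7$. If a code $\kappa'$ is obtained from a selected code $\kappa$ by a step, then $\kappa'$ is selected, and
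its largest entry occurs at most twice.
\end{lemma}

\begin{proof}
In every case $\kappa'$ will be linked or will end in a unique largest entry, which gives the second assertion.

\emph{Case 1: $\kappa=(\alpha,3,L+1,4^j,L)$ has form} (II). The second last entry is at least 4, so the step is (a). If
$j=0$, then $\kappa'=(\alpha,3,L,L+1)$, which is selected by $(*)$. If $j\ge1$, then
$\kappa'=(\alpha,3,L+1,4^{j-1},3,L+1)$, which has form (III).

In the remaining cases $\kappa$ does not have form (II), so its last entry $L$ is a largest entry, and $L\ge4$.

\emph{Case 2: the second last entry of $\kappa$ is at least} 4. The step is (a), and $\kappa'$ ends in the unique
largest entry $L+1$. If $\kappa'$ were not selected, $(*)$ would give $\kappa=(4^j,L,\alpha,4,L)$ with $L\ge5$ and all
entries of $\alpha$ less than $L$. But then $(\alpha,4,L,4^j,L)$ is a different rotation of $\kappa$ and has form (I),
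so $\kappa$ would not be selected.

\emph{Case 3: the second last entry of $\kappa$ is} 3. Then $\kappa$ has form (III) or was selected by the second part
of the rule. Either way,
\begin{equation}\label{eq:three}
\text{every entry of $\kappa$ equal to $L$ is cyclically preceded by 3.}
\end{equation}
Consider step (b), from $(\gamma,D,4^j,3,L)$ to $\kappa'=(\gamma,D+2,4^j,L+1)$. The entries of $\gamma$ are at most
$L$, and $L+1\ge5$.
\begin{itemize}
\item If $D\le L-2$, then $\kappa'$ ends in a unique largest entry that is not preceded by 3, and $(*)$ applies.
\item If $D=L-1$, then $\kappa'$ has form (I).
\item If $D=L$, then by \eqref{eq:three} the list $\gamma$ is nonempty and ends in 3, so $\kappa'$ has form (II).
\end{itemize}
After step (c) or (d), $\kappa'$ ends in a unique largest entry preceded by 4, and $(*)$ applies. The same holds after
step (e) provided $L\ge6$. In that step $n=4j+3+L$, so $L$ is even. If $L=4$, then \eqref{eq:three} forces $j=0$ and
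$n=7$, which was excluded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for odd $n\ne7$]
Let $W$ be the set of marked stems whose codes are selected. By Lemmas~\ref{lem:parent} and~\ref{lem:closed}, $W$ is a
tree. (For $n=3$ and $n=5$ there are no codes, and $W$ is empty.) By Proposition~\ref{prop:tree} it remains to show
that $W$ is complete.

Fix a necklace and a word $x$ in it. For each marker $p$ of $x$, exactly one cyclic shift of $x$ is anchored and has
the image of $p$ as its last ascent: the shift that brings the next ascent after $p$ to position 1. (If $p$ is the only
ascent, the next ascent is $p$ itself.) In this way the markers of $x$ correspond bijectively to the anchored words of
the necklace whose last ascent is a marker. By Lemma~\ref{lem:same}, these are the words of the necklace that lie in
$B$ or in some $N_w$ with $w$ marked.

If $x$ has one marker, there is one such word, and it lies in $B$ by Lemma~\ref{lem:same}. If $x$ has $k\ge2$ markers,
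none of the $k$ words lies in $B$. The codes of their stems are the $k$ distinct rotations of one code, and exactly one
of these is selected. In both cases $B\cup\bigcup_{w\in W}N_w$ contains exactly one word of the necklace.
\end{proof}

\paragraph{7 curves.} We apply Proposition~\ref{prop:draw} directly. The 18 swaps
\[
3,4,5,\ \ 2,4,3,4,3,5,\ \ 4,3,2,\ \ 6,\ \ 1,2,3,4,5
\]
form $\sigma(\{01\})$ with one extra lens inserted. They take $(2,3,4,5,6,7,1)$ to $(4,5,6,7,1,2,3)$ and create the
following sets, arranged by size:
\[
\begin{gathered}
4;\qquad 25,\ 24,\ 45;\qquad 235,\ 257,\ 256,\ 245,\ 456;\\
2356,\ 2357,\ 2567,\ 2456,\ 4567;\qquad 23567,\ 24567,\ 14567;\qquad 124567.
\end{gathered}
\]
Sets of equal size in this list have different cyclic sequences of differences modulo 7, so each of the 18 necklaces
occurs once. This completes the existence statement of Theorem~\ref{thm:main}, and the necessity of primality is
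Henderson's theorem \cite{Hen63,WW08}.\qed

\paragraph{11 curves.} As an example, Table~\ref{tab:11} lists the whole tree for $n=11$. Substituting it into
\eqref{eq:rec} gives the 186 crossings of one sector of a simple symmetric 11-Venn diagram.

\begin{table}[ht]
\centering\small
\begin{tabular}{llr}
\toprule
selected code & stems $w$ & $\sum|N_w|$\\
\midrule
$(3,8)$ & 01, 0101 & 24\\
$(4,7)$ & 010, 011, 01010, 01011 & 40\\
$(5,6)$ & 0100, 0110, 0111, 010100, 010110, 010111 & 48\\
$(3,3,5)$ & 01001, 01101, 0101001, 0101101 & 24\\
$(3,4,4)$ & 010010, 010011, 011010, 011011, & \\
 & 01010010, 01010011, 01011010, 01011011 & 32\\
\bottomrule
\end{tabular}
\caption{The 24 stems of the tree for $n=11$. With the 18 words of $B$ they account for
$186=(2^{11}-2)/11$ necklaces.}
\label{tab:11}
\end{table}

\section{Properties}\label{sec:properties}
Being convex, our diagrams are monotone \cite{BGR99}: a region inside $d$ curves, $0<d<n$, is adjacent to a region
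inside $d-1$ curves and to one inside $d+1$. In this they are like the diagrams of \cite{MR12,MR14} and unlike those of
\cite{Dzo26}. They are also very numerous. Call two diagrams \emph{isomorphic} if a homeomorphism of the sphere carries
one family of curves to the other.

\begin{theorem}\label{thm:count}
There is a constant $a>0$ such that, for every sufficiently large prime $n$, there are at least $2^{a2^n/n^6}$ pairwise
non-isomorphic simple symmetric $n$-Venn diagrams with smooth, strictly convex curves.
\end{theorem}

A simple $n$-Venn diagram is a planar map with $2^{n+1}-4$ edges, and the number of planar maps is exponential in the
number of edges \cite{Tut63}. So there are only $2^{O(2^n)}$ simple diagrams in all, and the bound is sharp up to a
polynomial factor in the exponent.

\begin{proof}
\emph{Different trees give different dual graphs.} The dual graph of a diagram is the subgraph of the $n$-cube in which
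two words are adjacent when their regions share an arc. Let $W\ne W'$ be complete trees, and let $w$ be a shortest stem
in just one of them, say $w\in W\setminus W'$. Then $\sigma_w$, formed from the respective tree, occurs forwards or
backwards in both $\sigma(W)$ and $\sigma(W')$. Put $y=w\,01\,0^{n-|w|-2}$ and $z=w\,11\,0^{n-|w|-2}$.

For $W'$ we have $\sigma_w=\delta_w$, and after its first swap both $y$ and $z$ are initial segments, so their regions
share an arc. For $W$, the word $z$ is an initial segment of the first order in \eqref{eq:stages} but not of the
second, and $y$ is an initial segment of the fourth order but not of the third. So the region $z$ closes during the
first part of $\sigma_w$, and the region $y$ opens during the third. Every level occurs in every sector, so each of the
two regions spans an angle of at most $2\pi/n$. They therefore occupy disjoint ranges of angles and share no arc.

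Isomorphic diagrams have dual graphs that differ by one of the $2^nn!$ automorphisms of the cube. It now suffices to
find $2^{\Omega(2^n/n^6)}$ complete trees.

\emph{Many trees.} Let $W$ be the tree of Section~\ref{sec:prime}, and put $r=\lceil2\log_2n\rceil$ and $K=r+5$. Let
$U$ be the set of words of length $n-3K-15$ in which every factor of length $r$ contains $01$. A random word of that
length fails this condition with probability at most $n(r+1)2^{-r}=o(1)$, so $|U|=\Omega(2^n/n^6)$. For $u\in U$ let
$X_u$ be the set of words
\[
P_1P_2P_3\,011\,u,\qquad P_i=011\,s_i\,01\,t_i,\quad s_i\in\{0,1\},\quad t_i\in T_{K-2}.
\]
All words of $X_u$ have the same markers, and the gaps starting from position 1 begin $4,K,4,K,4,K$. The remaining gaps
are at most $r+4<K$, because consecutive ascents in $011\,u\,01$ are at most $r+2$ apart and, for every ascent $p$,
either $p$ or $p+2$ is a marker. The three gaps equal to $K$ thus determine where the word starts, and distinct words
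of $\bigcup_uX_u$ lie in distinct necklaces.

Fix $u$ and $i\in\{1,2,3\}$, and shift the words of $X_u$ so that they end with $P_i$. The result is a union of sets
$N_w$, over a nonempty set $W_{u,i}$ of marked stems with a common code ending in $4,K$. This code has three largest
entries, so its class has no linked code, and the selected rotation ends in one of the three. Hence
$W_{u,i}\subseteq W$ for exactly one $i$, and the other two sets are disjoint from $W$.

The parent of a stem in any $W_{u,i}$ has a code that ends in the unique largest entry $K+1$ and contains $K$ twice. By
$(*)$ this parent lies in $W$, and it lies in none of the sets $W_{u',i'}$. By Lemma~\ref{lem:closed}, no stem in any
$W_{u,i}$ is the parent of a stem in $W$. So we may replace the set $W_{u,i}$ contained in $W$ by any of
$W_{u,1},W_{u,2},W_{u,3}$, independently for each $u\in U$, and still have a tree. The replacement does not change
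which necklaces are covered or how often. This gives $3^{|U|}$ complete trees.
\end{proof}

We do not know whether the diagrams can be chosen to have polar symmetry as well, that is, a further symmetry on the
sphere that exchanges the innermost and outermost regions.

\section*{Tool and computational resource disclosure}
The construction and this text were produced by an AI system (Claude, Anthropic). No program was run, either to find
the diagrams or to check the examples, and the proofs have not been formally verified.

\begin{thebibliography}{99}\small
\bibitem{BGR99} B. Bultena, B. Gr\"unbaum and F. Ruskey, Convex drawings of intersecting families of simple closed
curves, \emph{Proc. 11th Canadian Conference on Computational Geometry} (1999), 18--21.
\bibitem{Dzo26} C. Dzoba, Simple symmetric Venn diagrams with 17, 19 and 23 curves, arXiv:2609.26546 (2026).
\bibitem{Edw98} A. W. F. Edwards, Seven-set Venn diagrams with rotational and polar symmetry, \emph{Combin. Probab.
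Comput.} 7 (1998), 149--152.
\bibitem{GKS04} J. Griggs, C. E. Killian and C. D. Savage, Venn diagrams and symmetric chain decompositions in the
Boolean lattice, \emph{Electron. J. Combin.} 11 (2004), R2.
\bibitem{Gru75} B. Gr\"unbaum, Venn diagrams and independent families of sets, \emph{Math. Mag.} 48 (1975), 12--23.
\bibitem{Gru92} B. Gr\"unbaum, Venn diagrams II, \emph{Geombinatorics} 2 (1992), 25--32.
\bibitem{Ham02} P. Hamburger, Doodles and doilies, non-simple symmetric Venn diagrams, \emph{Discrete Math.} 257
(2002), 423--439.
\bibitem{Hen63} D. W. Henderson, Venn diagrams for more than four classes, \emph{Amer. Math. Monthly} 70 (1963),
424--426.
\bibitem{KRSW04} C. E. Killian, F. Ruskey, C. D. Savage and M. Weston, Half-simple symmetric Venn diagrams,
\emph{Electron. J. Combin.} 11 (2004), R86.
\bibitem{MMR12} K. Mamakani, W. Myrvold and F. Ruskey, Generating simple convex Venn diagrams, \emph{J. Discrete
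Algorithms} 16 (2012), 270--286.
\bibitem{MR12} K. Mamakani and F. Ruskey, A new rose: the first simple symmetric 11-Venn diagram, arXiv:1207.6452
(2012).
\bibitem{MR14} K. Mamakani and F. Ruskey, New roses: simple symmetric Venn diagrams with 11 and 13 curves,
\emph{Discrete Comput. Geom.} 52 (2014), 71--87.
\bibitem{MSS73} N. Metropolis, M. L. Stein and P. R. Stein, On finite limit sets for transformations on the unit
interval, \emph{J. Combin. Theory Ser. A} 15 (1973), 25--44.
\bibitem{RSW06} F. Ruskey, C. D. Savage and S. Wagon, The search for simple symmetric Venn diagrams, \emph{Notices
Amer. Math. Soc.} 53 (2006), 1304--1311.
\bibitem{Tut63} W. T. Tutte, A census of planar maps, \emph{Canad. J. Math.} 15 (1963), 249--271.
\bibitem{Ven80} J. Venn, On the diagrammatic and mechanical representation of propositions and reasonings,
\emph{Philos. Mag.} (5) 10 (1880), 1--18.
\bibitem{WW08} S. Wagon and P. Webb, Venn symmetry and prime numbers: a seductive proof revisited, \emph{Amer. Math.
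Monthly} 115 (2008), 645--648.
\end{thebibliography}

\end{document}
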